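\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\newcommand{\pnum}[1]{\textup{(}#1\textup{)}}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Zp}{\mathbb Z_{(p)}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[The growth threshold for integer-valued divided differences]
{The growth threshold for functions with integer-valued divided differences}
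\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $m\geq 1$ and consider rational sequences $s_n$ with integer-valued
$m$th divided difference. We show that the bound $s_n\ll\theta^n$ forces
$s_n$ to be a polynomial in $n$ whenever
$\theta<e^{1+\frac12+\cdots+\frac1m}$, and that this constant is optimal.
More precisely, put
$D_m(n)=\prod_{j=1}^m\lcm(1,\ldots,[n/j])$.
Then $s_n\ll D_m(n)\exp(-C_m\sqrt{n\log n})$ suffices, while uncountably
many such sequences satisfy $|s_n|\leq D_m(n)$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Hall \cite{hall} and Ruzsa \cite{ruzsa} proved in 1971 that a
congruence-preserving function $\NN\to\ZZ$ is a polynomial if it is
$O(\theta^n)$ for some $\theta<e-1$. O'Desky \cite{odesky} extended their
result to divided differences of any order. Write
$H_m=1+\frac12+\cdots+\frac1m$.

\begin{theorem*}[O'Desky]
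If $s\colon\NN\to\QQ$ has integer-valued $m$th divided difference and
$s(n)\ll\theta^n$ for some positive $\theta<e^{H_m}-1$, then $s$ is a
polynomial.
\end{theorem*}

Here the \emph{$m$th divided difference} is
\[
\delta_ms(n_0,\ldots,n_m)=\sum_{i=0}^m\frac{s(n_i)}{\prod_{j\neq i}(n_i-n_j)}
\qquad(n_0,\ldots,n_m\in\NN\text{ distinct}).
\]
We determine the optimal constant in this theorem for every $m$.

\begin{theorem}\label{thm:rate}
Let $m\geq1$ and let $s\colon\NN\to\QQ$ be a function such that
\begin{enumerate}
\item[\pnum{i}] $\delta_ms$ is integer-valued, and
\item[\pnum{ii}] $s(n)\ll\theta^n$ for some positive number $\theta<e^{H_m}$.
\end{enumerate}
Then $s$ is a polynomial. The conclusion fails for every $\theta>e^{H_m}$.
\end{theorem}

Our main result locates the threshold on a much finer scale. Define
\[
D_m(n)=\prod_{j=1}^m\lcm\big(1,2,\ldots,[n/j]\big),
\]
where an empty least common multiple is $1$. The prime number theorem gives
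$D_m(n)=e^{H_mn+o(n)}$, so Theorem~\ref{thm:rate} is a consequence of the
following statement.

\begin{theorem}\label{thm:fine}
For each $m\geq1$ there is a constant $C_m>0$ with the following property.
If $s\colon\NN\to\QQ$ is a function such that
\begin{enumerate}
\item[\pnum{i}] $\delta_ms$ is integer-valued, and
\item[\pnum{ii}] $s(n)\ll D_m(n)\exp\big(-C_m\sqrt{n\log n}\,\big)$,
\end{enumerate}
then $s$ is a polynomial. On the other hand, uncountably many functions
$s\colon\NN\to\ZZ$ satisfy \pnum{i} and $|s(n)|\leq D_m(n)$ for all $n$.
\end{theorem}

For instance, the classical error term in the prime number theorem shows
that (ii) holds if $s(n)\ll\exp(H_mn-n/(\log n)^B)$ for some $B>0$. Under
the Riemann hypothesis it holds if
$s(n)\ll\exp(H_mn-n^{1/2+\varepsilon})$ for some $\varepsilon>0$.

For $m\geq2$ we know of no earlier improvement on O'Desky's bound. The case
$m=1$ of Theorem~\ref{thm:rate} is the statement conjectured by Ruzsa
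\cite{ruzsa}. In that case Perelli and Zannier \cite{pz} showed that
$\theta<e$ forces $s$ to satisfy a linear recurrence with polynomial
coefficients, and they replaced $e-1$ by $e^{0.66}$. Zannier \cite{zannier}
reached $e^{0.75}$ using the arithmetic of $G$-functions. Delaygue
\cite{delaygue} treated $\theta<e$ when the generating series has at most
two singular directions; see also \cite{dr,kuperberg}.
Theorem~\ref{thm:fine} is stronger than Ruzsa's conjecture even for $m=1$,
since it applies to functions of exponential growth rate exactly $e$.

We do not decide the endpoint $\theta=e^{H_m}$ of Theorem~\ref{thm:rate},
nor whether $s(n)=o(D_m(n))$ suffices in Theorem~\ref{thm:fine}.

\subsection{Outline of the paper}

After recalling some background in \S\ref{sec:background}, we make a local
study of $G$-functions in \S\ref{sec:local}. We show that for most primes
$p$ there is a gap in the possible degrees of a $G$-function modulo $p$:
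if the reduction is a polynomial of degree at most $p^{3/2}$, then its
degree is bounded independently of $p$ (Theorem~\ref{thm:gap}).

The global part of the argument is in \S\ref{sec:global}. There we show that
a function as in Theorem~\ref{thm:fine} satisfies a linear recurrence with
polynomial coefficients (Proposition~\ref{prop:rec}). We use the pigeonhole
method of Perelli and Zannier \cite{pz}, with the order and the degree of
the recurrence balanced so that a saving of $\exp(-C\sqrt{n\log n})$ is
enough.

The two parts are combined in \S\ref{sec:proofs}. The resulting
Theorem~\ref{thm:general} holds over number fields. It gives the sharp form
of O'Desky's general result \cite[Theorem~5]{odesky}, and it proves a
conjecture of Kuperberg \cite{kuperberg}. The examples which show that our
bounds are sharp are built in \S\ref{sec:sharp}, following Hall.

\subsection*{Notation}
We write $a(n)\ll b(n)$ if $|a(n)|/b(n)$ is bounded, $[x]$ for the integer
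part of $x$, and $\nu_p$ for the $p$-adic valuation. The Chebyshev functions
are $\vartheta$ and $\psi$. We put $\lambda(n)=\sqrt{n\log n}$ and
$\lambda(0)=0$. A bar denotes reduction modulo $p$, and the zero polynomial
has degree $-\infty$.

Throughout, $K$ is a number field of degree $d$. For a place $v$ of $K$, the
local degree is $d_v$, the absolute value $|\cdot|_v$ extends the usual one
on $\QQ$, and $p_v$ is the residue characteristic if $v$ is finite. Thus
$\prod_v|x|_v^{d_v}=1$ for $x\in K^\times$. We fix disjoint finite sets of
places $S$ and $T$, with $S$ containing the archimedean places, and we put
$\Sigma=S\cup T$ and $d_\Sigma=\sum_{v\in\Sigma}d_v$.

\section{Background from difference calculus and arithmetic}
\label{sec:background}

\subsection{Finite differences}

For $s\colon\NN\to K$ put $(\Delta s)(n)=s(n+1)-s(n)$ and
$(Xs)(n)=ns(n)$. The \emph{finite differences} of $s$ are the numbers
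$c(n)=c_s(n)=(\Delta^ns)(0)$. They satisfy
\begin{equation}\label{eq:newton}
s(n)=\sum_{k=0}^n\binom nkc(k).
\end{equation}
So $s$ is a polynomial if and only if $c$ is eventually zero. If $s$
vanishes at $0,\ldots,n-1$, then $c(n)=s(n)$. We also have
\[
c_{\Delta s}(n)=c_s(n+1),\qquad c_{Xs}(n)=n\big(c_s(n)+c_s(n-1)\big),
\]
where $c_s(-1)=0$. It follows that, for $i,j\geq0$,
\begin{equation}\label{eq:forward}
c_{X^j\Delta^{i+j}s}(n)\in\ZZ\,c_s(n)+\ZZ\,c_s(n+1)+\cdots+\ZZ\,c_s(n+i+j).
\end{equation}

\begin{lemma}\label{lem:criterion}
Let $v$ be a finite place of $K$. Then $\delta_ms$ is $v$-integral if and
only if $|c(n)|_v\leq|D_m(n)|_v$ for all $n\geq m$.
\end{lemma}

\begin{proof}
Let $p=p_v$, and let $\tau_{p,m}(n)$ be the maximum of
$\nu_p(\prod_{i\in U}i)$ over the $m$-element subsets $U$ of
$\{1,\ldots,n\}$. O'Desky \cite[Theorem~3]{odesky} proved that
\[
\sup|\delta_ms|_v=\sup_{n\geq m}|c(n)|_v\,p^{\tau_{p,m}(n)}.
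\]
At most $\min(m,[n/p^k])$ elements of $U$ are divisible by $p^k$. Equality
holds for all $k$ when $U$ consists of $m$ integers of largest valuation.
Hence
\[
\tau_{p,m}(n)=\sum_{k\geq1}\min(m,[n/p^k])
=\sum_{j=1}^m\#\{k\geq1:p^k\leq n/j\}=\nu_p(D_m(n)).\qedhere
\]
\end{proof}

Note that $D_m(n)$ divides $D_m(n+1)$, that $p$ divides $D_m(p)$, and that
\begin{equation}\label{eq:Dpsi}
\log D_m(n)=\sum_{j=1}^m\psi(n/j)=H_mn+o(n).
\end{equation}
The asymptotic formula corresponds to \cite[Theorem~4]{odesky}.

\subsection{Boxes}

A \emph{box} is a family $B=(B_v)$ of positive numbers, indexed by the places
of $K$, with $B_v=1$ for almost all $v$. Put
\[
\vol B=\prod_vB_v^{d_v},\qquad
L(B)=\{x\in K:|x|_v\leq B_v\text{ for all }v\}.
\]
By the product formula, $L(B)=\{0\}$ if $\vol B<1$. Moreover there is a
constant $\gamma_K\geq1$ such that
\begin{equation}\label{eq:box}
\#L(B)\leq\max(1,\gamma_K\vol B),
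\end{equation}
and such that $\#L(B)\geq\gamma_K^{-1}\vol B$ if $B_v\in|K^\times|_v$ for
all finite $v$. See \cite[Chapter~V, \S1, Theorem~0]{lang}; for
\eqref{eq:box}, first round each finite radius down into the value group.

\subsection{$G$-functions}\label{sec:G}

A series $g=\sum c(n)y^n\in\QQ[\![y]\!]$ is a \emph{$G$-function} if it
satisfies a nonzero linear differential equation over $\QQ(y)$, and if both
$|c(n)|$ and the common denominator of $c(0),\ldots,c(n)$ grow at most
exponentially. Let $g$ be a nonzero $G$-function, and put
\[
\Theta=y\frac d{dy},\qquad\partial_k=\frac1{k!}\frac{d^k}{dy^k},
\qquad\text{so that}\quad\binom\Theta k=y^k\partial_k.
\]
Let $\cM\subset\QQ(\!(y)\!)$ be the $\QQ(y)$-span of $g$ and its
derivatives, and let $r$ be its dimension. The elements $e_i=\Theta^ig$
with $0\leq i<r$ form a basis of $\cM$. \emph{Coordinates} will always refer
to this basis. The minimal equation of $g$ is
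\[
\Theta^rg+a_{r-1}\Theta^{r-1}g+\cdots+a_0g=0,\qquad a_i\in\QQ(y).
\]
Choose a primitive polynomial $q\in\ZZ[y]$ such that each $q\,\partial_1e_i$
has polynomial coordinates. By induction, so does each $q^k\partial_ke_i$.
Let $\kappa_N$ be the least common denominator of the coefficients of the
coordinates of all the $q^k\partial_ke_i$ with $k\leq N$.

\begin{theorem*}[Andr\'e--Chudnovsky--Katz]
With this notation:
\begin{enumerate}
\item[\pnum{a}] $\log\kappa_N=O(N)$ as $N\to\infty$;
\item[\pnum{b}] the $a_i$ are regular at $y=\infty$, and the roots
$\alpha_1,\ldots,\alpha_r$ of
\[
\chi(z)=z^r+a_{r-1}(\infty)z^{r-1}+\cdots+a_0(\infty)
\]
are rational.
\end{enumerate}
\end{theorem*}

Part (a) is Galochkin's condition. It follows from the theorem of
D.~and G.~Chudnovsky \cite{chudnovsky}, applied to the linearly independent
$G$-functions $e_0,\ldots,e_{r-1}$. Part (b) says that $\infty$ is a regular
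singular point with rational exponents. It follows from (a) by results of
Bombieri, Andr\'e and Katz. See \cite[pp.~718--719]{andre} for the
statement, and \cite{dgs} or \cite{lepetit} for complete proofs.

\section{The degree of a $G$-function modulo $p$}\label{sec:local}

This section is devoted to the following theorem.

\begin{theorem}\label{thm:gap}
Let $g\in\QQ[\![y]\!]$ be a $G$-function. There are an integer $n_0$ and a
set of primes $\mathcal E$ with $\sum_{p\in\mathcal E}1/p<\infty$ for which
the following holds. If $p\notin\mathcal E$, if $g\in\Zp[\![y]\!]$, and if
$\bar g$ is a polynomial of degree at most $p^{3/2}$, then
$\deg\bar g\leq n_0$.
\end{theorem}

Zannier \cite{zannier} bounded the degrees of such reductions when $g$ is
algebraic, by reducing an algebraic equation for $g$ modulo $p$. We will
instead construct, for each $p$, a linear relation among high divided
derivatives of $g$. We may assume $g\neq0$, and we keep the notation of
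\S\ref{sec:G}.

\subsection{Lattices of divided derivatives}

Let $\cO_p$ be the localization of $\ZZ[y]$ at the prime ideal $p\ZZ[y]$.
It is a discrete valuation ring with uniformizer $p$ and fraction field
$\QQ(y)$, in which $y$ and $q$ are units. Define
\[
\Lambda_n=\sum_{k=0}^n\sum_{i=0}^{r-1}\cO_p\,\partial_ke_i\subset\cM.
\]
Then $\Lambda_0=\bigoplus_i\cO_pe_i$ and
$\Lambda_0\subset\Lambda_n\subset\kappa_n^{-1}\Lambda_0$, so each
$\Lambda_n$ is free of rank $r$. Call $p$ \emph{exceptional} if
$\Lambda_\ell\neq\Lambda_{\ell+p}$ for every integer $\ell$ with
$0\leq\ell\leq p^{3/2}$. The next lemma is an elementary substitute for the
Frobenius antecedents of Christol and Dwork \cite{cd}, which suggested it.

\begin{lemma}\label{lem:lattice}
\pnum{a} If $p$ is not exceptional, then there is an $\ell\leq p^{3/2}$ such
that $\Lambda_k\subset\Lambda_\ell$ for all $k<p^2$.

\pnum{b} The sum of $1/p$ over the exceptional primes converges.
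\end{lemma}

\begin{proof}
(a) The Taylor map $f\mapsto f(y+z)=\sum_j(\partial_jf)z^j$ sends $\ZZ[y]$
into $\cO_p[\![z]\!]$, and it sends polynomials with nonzero reduction to
units. So each $\partial_j$ preserves $\cO_p$. Leibniz's rule and the
identity $\partial_j\partial_k=\binom{j+k}j\partial_{j+k}$ now give
$\partial_j\Lambda_n\subset\Lambda_{n+j}$.

Choose $\ell\leq p^{3/2}$ with $\Lambda_\ell=\Lambda_{\ell+p}$. Then
$\Lambda_\ell$ is stable under $\partial_1$ and $\partial_p$. If
$k=k_1p+k_0$ with $0\leq k_0,k_1<p$, then
\[
\partial_p^{\,k_1}\partial_1^{\,k_0}=\frac{k!}{(p!)^{k_1}}\,\partial_k,
\]
and the scalar is a $p$-adic unit. Hence $\partial_ke_i\in\Lambda_\ell$ for
all $k<p^2$.

(b) Let $N\geq2$ be real, let $\kappa=\kappa_{[N]}$, and let $p$ be
exceptional with $N^{2/3}\leq p\leq N$. Since $N\leq p^{3/2}$, we have
\[
\Lambda_0\subsetneq\Lambda_p\subsetneq\cdots\subsetneq\Lambda_{p[N/p]}
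\subset\kappa^{-1}\Lambda_0.
\]
The $\cO_p$-module $\kappa^{-1}\Lambda_0/\Lambda_0$ has length
$r\nu_p(\kappa)$, so $r\nu_p(\kappa)\geq[N/p]\geq N/(2p)$. Multiply by
$\log p\geq\frac23\log N$ and sum over $p$. Galochkin's condition gives
\[
\sum_{\substack{N^{2/3}\leq p\leq N\\p\text{ exceptional}}}\frac1p
\leq\frac{3r\log\kappa}{N\log N}=O\Big(\frac1{\log N}\Big).
\]
Finally take $N=2^{(3/2)^j}$ and sum over $j\geq0$.
\end{proof}

\subsection{Operators which lower the degree at infinity}

The degree of a rational function is the degree of its numerator minus that
of its denominator. For $j\geq0$, let $\cM_j$ be the set of elements of
$\cM$ all of whose coordinates have degree at most $-j$. For $k\geq1$ define
\[
P_k(z)=\prod_{i=1}^r\binom{\alpha_i-z}k
=\frac{(-1)^{rk}}{(k!)^r}\prod_{j=0}^{k-1}\chi(z+j).
\]

\begin{lemma}\label{lem:infinity}
Each $\cM_j$ is stable under $\Theta$, and $P_k(\Theta)g\in\cM_k$.
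\end{lemma}

\begin{proof}
The operator $\Theta$ does not raise the degree of a rational function, and
$\Theta e_i\in\cM_0$ because the $a_i$ are regular at $\infty$. This proves
the first claim. The classes of the $y^{-j}e_i$ form a $\QQ$-basis of
$\cM_j/\cM_{j+1}$. Since $(\Theta+j)(y^{-j}e_i)=y^{-j}\Theta e_i$, the
operator $\Theta+j$ acts on this quotient by the companion matrix of $\chi$.
Therefore $\chi(\Theta+j)\cM_j\subset\cM_{j+1}$. Apply this for
$j=0,\ldots,k-1$, starting from $g\in\cM_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}

Let $n_0\geq0$ be an integer with $n_0\geq\alpha_i$ for all $i$, and let $h$
be a common denominator of the $\alpha_i$. Given a prime $p$, put
$k=p[p^{2/3}]$. Every sufficiently large $p$ divides neither $h$ nor the
leading coefficient of $q$, and satisfies
\begin{equation}\label{eq:large}
rp^{3/2}\deg q<k,\qquad rk<p^2,\qquad
h\big(\max_i|\alpha_i|+p^{3/2}+k\big)<p^2.
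\end{equation}
Let $\mathcal E$ consist of the exceptional primes and the finitely many
primes for which one of these conditions fails. By
Lemma~\ref{lem:lattice}(b), $\sum_{p\in\mathcal E}1/p<\infty$.

Suppose, for a contradiction, that $p\notin\mathcal E$, that
$g=\sum c(n)y^n$ lies in $\Zp[\![y]\!]$, and that $\bar g$ is a polynomial
of degree $t$ with $n_0<t\leq p^{3/2}$. Let $\ell$ be as in
Lemma~\ref{lem:lattice}(a).

We first show that $P_k(t)$ is a $p$-adic unit. For each $i$, exactly $k/p$
of the numbers $\alpha_i-t-j$ with $0\leq j<k$ are divisible by $p$. None is
divisible by $p^2$, because $h(\alpha_i-t-j)$ is a nonzero integer of
absolute value less than $p^2$. As $\nu_p(k!)=k/p$, each
$\binom{\alpha_i-t}k$ is a unit, as required.

Since $\alpha_i\in\Zp$, the polynomial $P_k$ maps $\NN$ into $\Zp$. The
series
\[
u=P_k(\Theta)g=\sum_{n\geq0}P_k(n)c(n)y^n
\]
therefore lies in $\Zp[\![y]\!]$, and $\bar u$ is a polynomial of degree
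exactly $t$. Furthermore $P_k$ is a $\Zp$-linear combination of the
$\binom zj$ with $j\leq rk$. It follows that
$u\in\Lambda_{rk}\subset\Lambda_\ell$ and that $q^{rk}u$ has polynomial
coordinates. By Lemma~\ref{lem:infinity}, these coordinates have degree at
most $rk\deg q-k$.

The module $\Lambda_\ell$ is generated by the series
\[
\binom\Theta je_i=\sum_{n\geq0}\binom njn^ic(n)y^n
\qquad(0\leq j\leq\ell,\ 0\leq i<r).
\]
Since $\cO_p$ is local, some $r$ of them, say $b_1,\ldots,b_r$, form a
basis. Each $b_i$ lies in $\Zp[\![y]\!]$, and $\bar b_i$ is a polynomial of
degree at most $t$. Also $b_i\in\cM_0$, so the coordinates of $q^\ell b_i$
are polynomials of degree at most $\ell\deg q$.

Let $W\neq0$ be the determinant of the coordinates of
$q^\ell b_1,\ldots,q^\ell b_r$. Let $W_i$ be the determinant obtained on
replacing $q^\ell b_i$ by $q^{rk}u$. Then $W,W_i\in\QQ[y]$,
\[
\deg W_i\leq(r-1)\ell\deg q+rk\deg q-k,
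\]
and Cramer's rule gives
\begin{equation}\label{eq:cramer}
Wq^{rk}u=\sum_{i=1}^rW_i\,q^\ell b_i.
\end{equation}
The $q^\ell b_i$ form a basis of $\Lambda_\ell$, and this module contains
$q^{rk}u$. Hence $W_i/W\in\cO_p$. Multiply $W$ and the $W_i$ by a common
power of $p$ so that $W\in\Zp[y]$ and $\overline W\neq0$. Then
$W_i\in\cO_p\cap\QQ[y]=\Zp[y]$.

We can now reduce \eqref{eq:cramer} modulo $p$, and both sides become
polynomials. Since $\deg\bar q=\deg q$, the left side has degree at least
$rk\deg q+t$. The right side has degree at most
$r\ell\deg q+rk\deg q-k+t$. Thus $k\leq r\ell\deg q\leq rp^{3/2}\deg q$,
which contradicts \eqref{eq:large}. \qed

\begin{corollary}\label{cor:G}
Let $g\in\QQ[\![y]\!]$ be a $G$-function, and let $\mathcal P$ be a set of
primes with $\sum_{p\in\mathcal P}1/p=\infty$. Suppose that, for each
$p\in\mathcal P$, the series $g$ is $p$-integral and $\bar g$ is a
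polynomial of degree less than $p$. Then $g$ is a polynomial.
\end{corollary}

\begin{proof}
The set $\mathcal P\setminus\mathcal E$ is infinite. For $n>n_0$, each of
its members divides the numerator of the coefficient of $y^n$.
\end{proof}

\section{Recurrences at the critical growth rate}\label{sec:global}

\subsection{Tame bounds}

Let $A\geq0$. We call a function $\phi\colon\NN\to\RR_{>0}$
\emph{$A$-tame} if
\[
\phi(n+h)\leq\phi(n)\exp\big(A(h+\sqrt n\,)\big)
\qquad\text{for all }n,h\in\NN.
\]
A tame function grows at most exponentially, as one sees by taking $n=0$.
The function $\theta^n$ is $A$-tame for $A=\max(0,\log\theta)$.

\begin{lemma}\label{lem:tame}
There is an absolute constant $A_0$ such that $D_m(n)e^{-C\lambda(n)}$ is
$mA_0$-tame for all $m\geq1$ and all $C\geq0$.
\end{lemma}

\begin{proof}
The function $\lambda$ is nondecreasing on $\NN$. By \eqref{eq:Dpsi}, it is
enough to prove that $\psi(x+h)-\psi(x)\leq A_0(h+\sqrt x)$ for all real
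$x,h\geq0$. If $x\leq4$ or $h\geq x$, this follows from
$\psi(x+h)=O(x+h)$. Otherwise put $h'=h+\sqrt x$. By the Brun--Titchmarsh
inequality \cite[Theorem~2]{mv}, the interval $(x,x+h']$ contains at most
$2h'/\log h'$ primes. Hence
\[
\vartheta(x+h)-\vartheta(x)\leq\frac{2h'}{\log\sqrt x}\,\log(2x)\leq6h'.
\]
It remains to note that $\psi(x)\geq\vartheta(x)$ and that
$\psi(x+h)-\vartheta(x+h)=O(\sqrt x)$.
\end{proof}

\subsection{Construction of the recurrence}

\begin{proposition}\label{prop:rec}
Let $A\geq0$ and put $C=2d_\Sigma(3A+3d+2)+3$. Let $\phi_v$ be an $A$-tame
function for each $v\in\Sigma$. Let $D(0),D(1),\ldots$ be positive integers,
each dividing the next. Suppose that $s\colon\NN\to K$ and its finite
differences $c$ satisfy
\begin{enumerate}
\item[\pnum{i}] $|c(n)|_v\leq|D(n)|_v$ for all $n$ and all $v\notin\Sigma$;
\item[\pnum{ii}] $|s(n)|_v\ll\phi_v(n)$ for $v\in S$, and
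$|c(n)|_v\ll\phi_v(n)$ for $v\in T$;
\item[\pnum{iii}]
$\displaystyle\prod_{v\in\Sigma}\phi_v(n)^{d_v}
\prod_{v\notin\Sigma}|D(n)|_v^{d_v}\ll e^{-C\lambda(n)}$.
\end{enumerate}
Then there are polynomials $Q_0,Q_1,\ldots,Q_R\in\ZZ[z]$, not all zero, such
that $\sum_{h=0}^RQ_h(n)(\Delta^hs)(n)=0$ for all $n\in\NN$.
\end{proposition}

\begin{proof}
Put $A_1=3A+3d+2$ and $C_1=d_\Sigma A_1+1$, so that $C=2C_1+1$. Let $M$ be
an upper bound for the implied constants in (ii) and (iii). Take an integer
$N$ which is sufficiently large in terms of $K$ and $M$, and define
\[
I=\lceil\lambda(N)\rceil,\qquad
J=\Big\lceil\frac{2dN}{\lambda(N)}\Big\rceil,\qquad
Z=\big\lceil e^{C_1\lambda(N)/d}\big\rceil,\qquad
\mu(n)=\lambda(\max(n,N)).
\]
Then $IJ\geq2dN$. For all $n\in\NN$ we have
\begin{equation}\label{eq:params}
I+J\leq2\mu(n),\qquad\sqrt n\leq\mu(n),\qquad J\log(n+1)\leq3d\mu(n).
\end{equation}
To see the last inequality, note that $J\leq2d\sqrt{n/\log n}+1$ when
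$n\geq N$; the case $n<N$ follows from the case $n=N$. By tameness,
\begin{equation}\label{eq:shift}
\phi_v(n+h)\leq\phi_v(n)e^{3A\mu(n)}\qquad(0\leq h\leq I+J).
\end{equation}

For an array of integers $a=(a_{ij})$ with $|a_{ij}|\leq Z$, consider the
auxiliary function
\[
F_a=\sum_{i=0}^{I-1}\sum_{j=0}^{J-1}a_{ij}X^j\Delta^{i+j}s.
\]
Define a box $B(n)$ by
\[
B_v(n)=\begin{cases}
Z\phi_v(n)e^{A_1\mu(n)}&\text{if $v$ is archimedean},\\
\phi_v(n)e^{A_1\mu(n)}&\text{if $v\in\Sigma$ is finite},\\
|D(n)|_v&\text{if $v\notin\Sigma$}.
\end{cases}
\]
We claim that
\begin{equation}\label{eq:claim}
F_a(0)=\cdots=F_a(n-1)=0\quad\Longrightarrow\quad F_a(n)\in L(B(n)).
\end{equation}
If $v$ is archimedean, then \eqref{eq:params} and \eqref{eq:shift} give
\[
|F_a(n)|_v\leq IJZ\,(n+1)^J\,2^{I+J}M\phi_v(n)e^{3A\mu(n)}\leq B_v(n),
\]
because $IJM\,2^{I+J}\leq e^{2\mu(n)}$ for large $N$. If $v\in S$ is finite,
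the ultrametric inequality gives
$|F_a(n)|_v\leq M\phi_v(n)e^{3A\mu(n)}\leq B_v(n)$. At the remaining places
we use the vanishing hypothesis. It implies that $F_a(n)=c_{F_a}(n)$, which
by \eqref{eq:forward} is a $\ZZ$-linear combination of
$c(n),\ldots,c(n+I+J)$. For $v\in T$ the required bound follows from (ii)
and \eqref{eq:shift}. For $v\notin\Sigma$ it follows from (i), since $D(n)$
divides every $D(n+h)$. This proves \eqref{eq:claim}.

By (iii), and since $\gamma_KM\leq e^{\lambda(N)}$ for large $N$,
\begin{equation}\label{eq:volume}
\gamma_K\vol B(n)\leq Z^d\exp\big(C_1\mu(n)-C\lambda(n)\big).
\end{equation}
For $n<N$ the right side is at most $Z^{2d}$, and so
$\#L(B(n))\leq Z^{2d}$ by \eqref{eq:box}.

Now let $a$ range over the $(Z+1)^{IJ}$ arrays with entries in
$\{0,\ldots,Z\}$. Apply \eqref{eq:claim} to differences of such arrays. It
shows that, for $n<N$, there are at most $Z^{2d}$ possibilities for $F_a(n)$
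once $F_a(0),\ldots,F_a(n-1)$ are given. The vector
$(F_a(0),\ldots,F_a(N-1))$ therefore takes at most $Z^{2dN}<(Z+1)^{IJ}$
values. Subtracting two arrays with the same vector, we find $a\neq0$ with
$|a_{ij}|\leq Z$ and $F_a(0)=\cdots=F_a(N-1)=0$.

For $n\geq N$ we have $\mu(n)=\lambda(n)$ and
$Z^d\leq2^de^{C_1\lambda(n)}$. Thus \eqref{eq:volume} gives
\[
\vol B(n)\leq2^de^{-\lambda(n)}<1,
\]
and $L(B(n))=\{0\}$. By \eqref{eq:claim} and induction on $n$, the function
$F_a$ vanishes identically. The polynomials
$Q_h(z)=\sum_{i+j=h}a_{ij}z^j$ are not all zero, and they give the required
relation.
\end{proof}

\section{Proof of Theorems \ref{thm:rate} and \ref{thm:fine}}
\label{sec:proofs}

We begin with a general statement, from which the polynomiality assertions
in the introduction will follow.

\begin{theorem}\label{thm:general}
Let $s\colon\NN\to K$ satisfy the hypotheses of Proposition~\ref{prop:rec}.
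Suppose in addition that the sum of $1/p$, taken over the primes $p$ which
divide $D(p)$, diverges. Then $s$ is a polynomial.
\end{theorem}

\begin{proof}
Let $\beta$ be an algebraic integer of $K$, and put
\[
f_\beta(x)=\sum_{n\geq0}\Tr_{K/\QQ}(\beta s(n))x^n,\qquad
g_\beta(y)=\sum_{n\geq0}\Tr_{K/\QQ}(\beta c(n))y^n.
\]
The recurrence of Proposition~\ref{prop:rec} has coefficients in $\ZZ[n]$,
so the coefficients of $f_\beta$ satisfy it too. Hence $f_\beta$ satisfies a
nonzero linear differential equation over $\QQ(x)$ \cite{stanley}. So does
$g_\beta$ over $\QQ(y)$, since \eqref{eq:newton} gives
\[
g_\beta(y)=\frac1{1+y}\,f_\beta\Big(\frac y{1+y}\Big).
\]
The numbers $c(n)$ are integral outside $\Sigma$. For $v\in\Sigma$, the
sequence $|c(n)|_v$ grows at most exponentially, because $\phi_v$ is tame
and $c(n)=\sum_k(-1)^{n-k}\binom nks(k)$. Thus $g_\beta$ is a $G$-function.

Let $p$ be a prime which divides $D(p)$ and lies below no place of $\Sigma$.
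At every place above $p$, the number $c(n)$ is integral for all $n$, and
$c(n)/p$ is integral for $n\geq p$. So $g_\beta$ is $p$-integral, and its
reduction is a polynomial of degree less than $p$. By Corollary~\ref{cor:G},
$g_\beta$ is a polynomial.

Let $\beta$ run through an integral basis of $K$. As the trace form is
nondegenerate, $c$ is eventually zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fine}]
Take $K=\QQ$, $S=\{\infty\}$, $T=\varnothing$ and $D=D_m$. Let $A=mA_0$ be
as in Lemma~\ref{lem:tame}, and let $C_m$ be the corresponding constant $C$
of Proposition~\ref{prop:rec}. Then
$\phi_\infty(n)=D_m(n)e^{-C_m\lambda(n)}$ is $A$-tame. By
Lemma~\ref{lem:criterion}, $c(n)\in D_m(n)\ZZ$ for $n\geq m$. After
multiplying $s$ by a positive integer, we may assume this for all $n$. Since
$\prod_p|D_m(n)|_p=D_m(n)^{-1}$, and since every prime $p$ divides $D_m(p)$,
Theorem~\ref{thm:general} shows that $s$ is a polynomial. The last assertion
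is Proposition~\ref{prop:hall}(a) below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
By \eqref{eq:Dpsi}, we have $\theta^n\ll D_m(n)e^{-C_m\lambda(n)}$ if
$\theta<e^{H_m}$, and $D_m(n)\ll\theta^n$ if $\theta>e^{H_m}$. Both
assertions now follow from Theorem~\ref{thm:fine}, because there are only
countably many polynomials over $\QQ$.
\end{proof}

The next corollary has the same three hypotheses as
\cite[Theorem~5]{odesky}. In the inequality required there, $\theta_v$ is
replaced by $1+\theta_v$ at the archimedean places and by
$\max(1,\theta_v)$ at the other places of $S$.

\begin{corollary}\label{cor:fields}
Let $m\geq1$. Let $\theta_v>0$ for $v\in S$, and let $R_v>1$ for $v\in T$.
Suppose that $s\colon\NN\to K$ satisfies
\begin{enumerate}
\item[\pnum{i}] $\delta_ms$ is $v$-integral for every $v\notin\Sigma$;
\item[\pnum{ii}] $|s(n)|_v\ll\theta_v^n$ for every $v\in S$;
\item[\pnum{iii}] for every $v\in T$, the function $s$ is interpolated by a
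power series converging on the disc $|x|_v<R_v$ in $\CC_{p_v}$.
\end{enumerate}
Put $\rho_v=p_v^{-1/(p_v-1)}R_v^{-1}$ for $v\in T$. Then $s$ is a polynomial
provided that
\begin{equation}\label{eq:fields}
\prod_{v\in S}\theta_v^{d_v}\prod_{v\in T}\rho_v^{d_v}<e^{dH_m}.
\end{equation}
\end{corollary}

\begin{proof}
Let $v\in T$, and let $\sum_kw_kx^k$ interpolate $s$. The $n$th finite
difference of $x^k$ vanishes for $k<n$, and it is an integer multiple of
$n!$ for $k\geq n$. Hence
$|c(n)|_v\leq|n!|_v\sup_{k\geq n}|w_k|_v$, which gives
$\limsup|c(n)|_v^{1/n}\leq\rho_v$. Choose numbers $\rho_v'>\rho_v$ for which
\eqref{eq:fields} remains true. Put $\phi_v(n)=(\rho'_v)^n$ for $v\in T$ and
$\phi_v(n)=\theta_v^n$ for $v\in S$.

By Lemma~\ref{lem:criterion}, a positive integer multiple of $s$ satisfies
hypothesis (i) of Proposition~\ref{prop:rec} with $D=D_m$. For $n\geq1$ we
have $p^{\nu_p(D_m(n))}\leq n^m$. The product formula and \eqref{eq:Dpsi}
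therefore give
\begin{equation}\label{eq:outside}
\prod_{v\notin\Sigma}|D_m(n)|_v^{d_v}=e^{-dH_mn+o(n)}.
\end{equation}
So the product in hypothesis (iii) of Proposition~\ref{prop:rec} decays
exponentially, and Theorem~\ref{thm:general} applies.
\end{proof}

One may also impose congruences at only some of the primes. The following
statement was conjectured by Kuperberg \cite[\S1]{kuperberg}, who proved it
for $\theta<e^{2\alpha/3}$.

\begin{corollary}\label{cor:primary}
Let $\mathcal P$ be a set of primes such that
$\sum_{p\in\mathcal P,\,p\leq x}\log p\sim\alpha x$ with $\alpha>0$. Suppose
that $s\colon\NN\to\ZZ$ satisfies $s(n+p)\equiv s(n)\pmod p$ for all
$n\in\NN$ and $p\in\mathcal P$. If $s(n)\ll\theta^n$ for some positive
$\theta<e^\alpha$, then $s$ is a polynomial.
\end{corollary}

\begin{proof}
For $p\in\mathcal P$ we have $(\Delta^ps)(n)\equiv s(n+p)-s(n)\equiv0\pmod p$.
Hence $c(n)$ is divisible by
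$D(n)=\prod_{p\in\mathcal P,\,p\leq n}p=e^{\alpha n+o(n)}$. Partial
summation shows that $\sum_{p\in\mathcal P}1/p=\infty$. Apply
Theorem~\ref{thm:general} with $K=\QQ$, $\Sigma=\{\infty\}$ and
$\phi_\infty(n)=\theta^n$.
\end{proof}

\section{Sharpness}\label{sec:sharp}

The examples in this section use nothing from
\S\S\ref{sec:local}--\ref{sec:global}. They are obtained by choosing the
finite differences one at a time, as Hall did for $m=1$
(\cite[p.~76]{hall}; see also \cite[Theorem~1]{dr}). Once
$c(0),\ldots,c(n-1)$ have been chosen, \eqref{eq:newton} reads
\[
s(n)=c(n)+t_n,\qquad\text{where }t_n=\sum_{k<n}\binom nkc(k)
\text{ is already known}.
\]

\begin{proposition}\label{prop:hall}
Let $m\geq1$.
\begin{enumerate}
\item[\pnum{a}] There are uncountably many $s\colon\NN\to\ZZ$ with
$\delta_ms$ integer-valued and $|s(n)|\leq D_m(n)$ for all $n$.
\item[\pnum{b}] There are only countably many $s\colon\NN\to\QQ$ with
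$\delta_ms$ integer-valued and $|s(n)|<\frac12D_m(n)$ for all large $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) At each step, exactly two integers $c(n)\in D_m(n)\ZZ$ satisfy
$-D_m(n)<c(n)+t_n\leq D_m(n)$. By Lemma~\ref{lem:criterion}, every sequence
of such choices gives a function with $\delta_ms$ integer-valued.

(b) Suppose the bound holds for $n\geq N$, where $N\geq m$. For each such
$n$, at most one $c(n)\in D_m(n)\ZZ$ satisfies
$|c(n)+t_n|<\frac12D_m(n)$. By Lemma~\ref{lem:criterion}, $s$ is determined
by $N$ and its first $N$ values.
\end{proof}

\begin{proposition}
If the left side of \eqref{eq:fields} is greater than $e^{dH_m}$, then
uncountably many functions $s\colon\NN\to K$ satisfy hypotheses
\pnum{i}--\pnum{iii} of Corollary~\ref{cor:fields}.
\end{proposition}

\begin{proof}
We identify a box $B$ with the set of adeles $x$ satisfying
$|x_v|_v\leq B_v$ for all $v$. Suppose that $B_v\in|K^\times|_v$ for all
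finite $v$, and that $\vol B$ is large enough in terms of $K$. We claim that
every translate $z+B$ contains at least two elements of $K$.

There is a box $W$, with radius $1$ at the finite places and some radius
$w\geq1$ at the archimedean places, such that $K+W$ is the whole adele ring.
By the lower bound stated after \eqref{eq:box}, there is a
$\xi\in K^\times$ with $|\xi|_v\leq B_v$ for finite $v$ and
$|\xi|_v\leq B_v/(2w)$ for archimedean $v$. Since $K+\xi W$ is also the
whole adele ring, some $x\in K$ lies in $z+\xi W$. Both $x$ and $x+\xi$ then
lie in $z+B$, which proves the claim.

Now fix a large constant $M$, and require at step $n$ that
\[
\begin{aligned}
|c(n)+t_n|_v&\leq M\theta_v^n&&(v\in S),\\
|c(n)|_v&\leq M\rho_v^n&&(v\in T),\\
|c(n)|_v&\leq|D_m(n)|_v&&(v\notin\Sigma).
\end{aligned}
\]
These conditions define a translate of a box. By \eqref{eq:outside}, its
volume is $M^{d_\Sigma}e^{\varepsilon n+o(n)}$ for some $\varepsilon>0$.
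Rounding the radii at the finite places of $\Sigma$ down into the value
groups changes the volume by a bounded factor. If $M$ is large enough, the
claim gives at least two choices of $c(n)\in K$ at every step.

The resulting functions satisfy (ii) by construction and (i) by
Lemma~\ref{lem:criterion}. For (iii), let $v\in T$ and $1\leq R<R_v$. On the
disc $|x|_v\leq R$, the Gauss norm of $\binom xn$ is at most
$R^np_v^{n/(p_v-1)}$, so that of $c(n)\binom xn$ is at most $M(R/R_v)^n$.
Thus $\sum_nc(n)\binom xn$ defines a power series which converges for
$|x|_v<R_v$ and interpolates $s$.
\end{proof}

\begin{remark*}
By Proposition~\ref{prop:hall}, the passage from countably many to
uncountably many functions takes place within a factor $2$ of $D_m(n)$. We
do not know whether the countable set in part (b) contains anything other
than polynomials. The factor $\exp(-C_m\sqrt{n\log n})$ in
Theorem~\ref{thm:fine} is needed only in Proposition~\ref{prop:rec}. There a
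recurrence with $IJ\gg N$ unknown coefficients costs a factor
$\exp(O(I+J\log N))$, and our choice of $I$ and $J$ minimizes the order of
magnitude of the exponent.
\end{remark*}

\end{document}
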